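\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}

\title{Statistical ping-pong in Thompson's group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We divide Thompson's group $F$ into two sets, one containing nearly all of every long $x_0$-segment of the Cayley graph, and the other nearly all of every long $x_1$-segment. Equivalently, every $x_0$-invariant mean on $F$ is singular to every $x_1$-invariant mean. This strengthens the nonamenability of $F$, and the proof is elementary and quantitative. The same holds for any two piecewise linear homeomorphisms of the interval, provided that one of them approaches exactly one end of an orbital of the group they generate.
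\end{abstract}

\maketitle

Thompson's group $F$ has no free subgroup of rank two, by a theorem of Brin and Squier \cite{BrSq}. Whether it is amenable was one of the open problems recorded by Burillo in \cite{Bu}, and it was settled only in 2026, when OpenAI proved that it is not \cite{OA}. Kim and Lodha \cite{KL} and Juschenko \cite{Ju} have given versions of that proof which show that the action on the dyadic rationals is not extensively amenable.

It is natural to ask how much of the behavior of a free group survives in $F$. Nonamenability says that no mean on $F$ is invariant under both generators $x_0$ and $x_1$. For the generators of a free group much more is true: the ping-pong partition separates all the means invariant under one generator from all the means invariant under the other. This is not a formal consequence of nonamenability, since it fails for the generators of the nonamenable group $\langle f,g\mid [f^2,g^2]\rangle$. The general theorems of Whyte \cite{Wh} and of Gaboriau and Lyons \cite{GL} find free group actions attached to any finitely generated nonamenable group, but they do not confine the free generators to prescribed cyclic directions.

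In this paper we prove that the generators of $F$ do have the stronger property. For every $N\ge2$ there is a set $A\subset F$ such that, for every $\om\in F$, all but a fraction $O((\log N)^{-2/9})$ of the points $\om,\om x_0,\dots,\om x_0^{N-1}$ are in $A$, and all but the same fraction of the points $\om,\om x_1,\dots,\om x_1^{N-1}$ are outside $A$. Nonamenability forbids finite sets which nearly fill the long segments of both directions through their points. Our result forbids finite sets which fill even one percent of them.

The phenomenon is as widespread as Brin's ubiquity theorem \cite{Br} suggests. That theorem finds a copy of $F$ in any group of piecewise linear homeomorphisms having an element which approaches exactly one end of an orbital. Our main result, Theorem \ref{main}, says that if $f$ or $g$ is such an element of $\langle f,g\rangle$, then a partition as above exists for $f$ and $g$ themselves, with the exceptional fraction tending to zero. It follows that piecewise powers of $f$ and $g$ generate a free product, and that elements with one bump and different supports satisfy an alternative in the style of Tits. Pairs outside this hypothesis are not classified here. Nor do we decide Bridson's question from \cite{Bu}, whether $F$ is quasi-isometric to $F\times\ZZ$.

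We take one idea from \cite{OA}: to color intervals recursively with vectors of a Hilbert space, applying a nonlinear map to the average color of some subintervals. There the map is the Benyamini--Sternfeld map without approximate fixed points \cite{BeSt}, and the averages concentrate because a mean invariant under the whole group makes many pairs of intervals interchangeable. No such symmetry is available to us. We use instead an explicit map which sends each vector to a nearly orthogonal one, logarithmic averages, and a counting argument along a single segment.

Section 1 contains the definitions and their translation to invariant means. The partition is constructed in section 2, for pairs which look like $x_0$ and $x_1$. The general theorem and its consequences are proved in section 3.

\section{Generalities on statistical ping-pong}

Let $\PL$ be the group of increasing piecewise linear homeomorphisms of $[0,1]$ with finitely many breakpoints, with product $(gh)(t)=g(h(t))$. Thompson's group $F$ is the subgroup generated by
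\[
x_0(t)=\begin{cases}2t& 0\le t\le \frac14,\\ t+\frac14& \frac14\le t\le\frac12,\\ \frac{t+1}2& \frac12\le t\le1,\end{cases}
\qquad
x_1(t)=\begin{cases}t& 0\le t\le\frac12,\\ \frac{1+x_0(2t-1)}2&\frac12\le t\le 1\end{cases}
\]
(see \cite{CFP}). Other conventions invert the generators or reverse the product. Neither change affects the results below.

An \emph{orbital} of a subgroup of $\PL$, or of an element, is a connected component of the set of points that it moves. If $(a,b)$ is an orbital of a subgroup containing $g$, we say that $g$ \emph{approaches} $b$ if it is not the identity on any interval $(b-\delta,b)$, and similarly for $a$.

Let $f$ and $g$ be elements of infinite order in a group $G$. An \emph{$f$-segment of length $N$} is a set $\{\om f^i: 0\le i<N\}$ with $\om\in G$. A set $A\subset G$ is an \emph{$(\eps,N)$-table} for $f$ and $g$ if
\begin{enumerate}
\item every $f$-segment of length $N$ has at most $\eps N$ points outside $A$, and
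\item every $g$-segment of length $N$ has at most $\eps N$ points in $A$.
\end{enumerate}
Such a set is also an $(\eps,mN)$-table for every integer $m\ge1$, and a $(2\eps,N')$-table for every $N'\ge N$. We say that $f$ and $g$ \emph{play statistical ping-pong} in $G$ if for every $\eps>0$ they have an $(\eps,N)$-table for some $N$. This is symmetric in $f$ and $g$, and is unchanged if either is replaced by its inverse.

Means on $G$ are the same as regular Borel probability measures on the Stone--\v Cech compactification $\beta G$, on which $G$ acts on the right by homeomorphisms. We write $\mu w$ for the image of a measure $\mu$ under $w\in G$, and $\mu(u)$ for the mean of a bounded function $u$ on $G$.

\begin{lemma}\label{means}
The elements $f$ and $g$ play statistical ping-pong if and only if every $f$-invariant mean is singular, as a measure on $\beta G$, to every $g$-invariant mean.
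\end{lemma}

\begin{proof}
Let $\mu$ range over the $f$-invariant means and $\nu$ over the $g$-invariant ones. If $A$ is an $(\eps,N)$-table, averaging over $N$ translates gives $\mu(G\setminus A)\le\eps$ and $\nu(A)\le\eps$. So the minimum of the two measures has mass at most $2\eps$, and one implication follows.

Conversely, if $\mu$ and $\nu$ are singular, the supremum of $\mu(u)-\nu(u)$ over the functions $u:G\to[0,1]$ is $1$. The pairs $(\mu,\nu)$ form a compact convex set. By the minimax theorem, given $\eps>0$ there is a single $u$ with $\mu(1-u)+\nu(u)\le\eps$ for all pairs. The set $A=\{u>1/2\}$ then satisfies $\mu(G\setminus A)\le2\eps$ and $\nu(A)\le2\eps$. It is a $(3\eps,N)$-table for large $N$. Otherwise, the uniform measures on longer and longer offending segments would accumulate at an invariant mean violating one of these two inequalities.
\end{proof}

\section{The construction of the table}

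We need two lemmas about Hilbert space. Let $P$ be the convex set of finitely supported vectors $v=(v_0,v_1,\dots)$ in $\ell^2$ with nonnegative entries and $\|v\|\le1$. The following map is a relative of Kakutani's fixed point free shift on the unit ball.

\begin{lemma}\label{phi}
For every $\alpha>0$ there is a map $\Phi:P\to P$ such that, for all $u,v\in P$,
\[
\|\Phi(v)\|=1,\qquad \langle\Phi(v),v\rangle\le\alpha,\qquad
\langle\Phi(u),\Phi(v)\rangle\ge1-\frac{2\|u-v\|}{\alpha^2}.
\]
\end{lemma}

\begin{proof}
For a finitely supported nonnegative sequence $m$, put $T_{-1}(m)=1$ and
\[
T_i(m)=\min\Bigl\{1,\ \alpha^{-2}\sum_{j\ge i}m_j\Bigr\},\qquad D_i(m)=T_{i-1}(m)-T_i(m)\qquad(i\ge0).
\]
The sequence $D(m)$ is nonnegative and finitely supported, and has sum $1$. Define $\Phi(v)_i=D_i(v^2)^{1/2}$, where $v^2=(v_j^2)_j$. This is a unit vector. If $i$ is the first index with $\Phi(v)_i>0$, then $T_i(v^2)<1$, so $\sum_{j\ge i}v_j^2<\alpha^2$. The Cauchy--Schwarz inequality gives $\langle\Phi(v),v\rangle\le\alpha$.

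Suppose that a single entry $m_j$ is increased by $s$, and let $\Delta_i$ be the resulting increase of $T_i$. The tail sums of $m$ decrease with $i$, and $x\mapsto\min\{1,x\}$ is concave. Hence
\[
0=\Delta_{-1}\le\Delta_0\le\dots\le\Delta_j\le s/\alpha^2,
\]
while $\Delta_i=0$ for $i>j$. So $D(m)$ changes by at most $2s/\alpha^2$ in the $\ell^1$ norm. Changing one entry at a time, we see that $D$ is $(2/\alpha^2)$-Lipschitz for that norm. Since $(\sqrt x-\sqrt y)^2\le|x-y|$,
\[
\|\Phi(u)-\Phi(v)\|^2\le\frac2{\alpha^2}\sum_j|u_j^2-v_j^2|\le\frac4{\alpha^2}\|u-v\|,
\]
which is the last assertion.
\end{proof}

For $n\ge1$, let
\[
H=\sum_{j=1}^n\frac1j,\qquad w_j=\frac1{jH}\quad(1\le j\le n).
\]
With these weights, the average of the future of a bounded sequence is close to the average of its past at most positions. This is the boundedness of the truncated Hilbert transform.

\begin{lemma}\label{log}
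Let $0\le s,t\le k$ and $N\ge n+k$ be integers, and let $(v_i)_{i\in\ZZ}$ be vectors of norm at most $1$ in a Hilbert space. Then
\[
\sum_{i=0}^{N-1}\Bigl\|\sum_{j=1}^n w_j\,(v_{i+s+j}-v_{i-t-j})\Bigr\|^2\le3N\Bigl(\frac{4k+6}H\Bigr)^2 .
\]
\end{lemma}

\begin{proof}
Only the $v_i$ with $-N\le i<2N$ appear, so we may set the others equal to zero. Let $W(z)=\sum_j w_jz^j$. By Parseval's identity, it is enough to prove that
\[
|z^sW(z)-z^{-t}W(z^{-1})|\le(4k+6)/H\qquad\text{for }|z|=1.
\]
The weights decrease, so $|(1-z)W(z)|\le2w_1=2/H$. Removing the factors $z^s$ and $z^{-t}$ therefore changes the left side by at most $4k/H$. Finally, $|W(z)-W(z^{-1})|\le6/H$ by the classical bound $|\sum_{j\le n}\sin(j\theta)/j|\le1+\pi/2$.
\end{proof}

The next result is the main construction. It does not use piecewise linearity.

\begin{proposition}\label{table}
Let $G$ be a group of increasing homeomorphisms of $[0,1]$, and let $f,g\in G$. Suppose that there are points $a<q<r<b$ such that
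\begin{enumerate}
\item $f$ fixes $a$ and $b$, and $f(t)>t$ on $(a,b)$,
\item $g$ is the identity on $[a,q]$, and
\item $g$ agrees with $f$ on $[r,b]$.
\end{enumerate}
Choose $k\ge1$ with $f^k(q)\ge r$. If $0<\eps<1$ and $N\ge k+\exp(700k\eps^{-9/2})$, then $f$ and $g$ have a $(41\eps,N)$-table.
\end{proposition}

\begin{proof}
Put $\alpha=\eps^2$, $\eta=\alpha^2/40$ and $n=N-k$, and take $\Phi$ and $w_j$ as above. Since $H\ge\log n\ge700k\eps^{-9/2}$ and $4k+6\le10k$, we have
\begin{equation}\label{const}
3\Bigl(\frac{4k+6}{\eta H}\Bigr)^2\le\eps,\qquad \frac{k+1}H\le\eps^2.
\end{equation}
Fix a finite set $K\subset G$. We will find a set $A$ which satisfies the required estimates on all $g$-segments, and on the $f$-segments contained in $K$. This is enough, because the space of subsets of $G$ is compact and each segment imposes a closed condition.

\smallskip\noindent\emph{The coloring.}
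Let $J=[q,r]$. For $i\ge k$ we have $f^i(J)\subset[r,b)$ and $f^{-i}(J)\subset(a,q]$. Therefore
\begin{equation}\label{onJ}
g^mf^i=f^{m+i}\quad\text{and}\quad g^mf^{-i}=f^{-i}\quad\text{on }J,\qquad\text{for }i\ge k,\ m\ge0.
\end{equation}
For $j\ge1$ let $h_j=g^{-k-j}f^k$. Then $h_j(q)>q$, because $f^k(q)>q$ and $g$ fixes $q$. Also $h_j(r)=g^{-j}(r)<r$, because $f^k(r)=g^k(r)$ and $g(r)>r$. So $h_j$ maps $J$ into its interior.

We assign to each $\om\in G$ a unit vector $p(\om)\in P$, which depends only on the restriction $\om|_J$. If this is not the restriction of an element of $K$, let $p(\om)=(1,0,0,\dots)$. For the finitely many other restrictions, let
\[
p(\om)=\Phi(I(\om)),\qquad\text{where}\quad I(\om)=\sum_{j=1}^nw_j\,p(\om h_j).
\]
This is a definition by induction on the length of $\om(J)$: the restriction of $\om h_j$ to $J$ is determined by $\om|_J$, and its image is strictly shorter. Now $I(\om)$ makes sense for all $\om\in G$. It is an average of colors inside $\om(J)$. We also consider averages to the left and to the right of that interval,
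\[
L(\om)=\sum_{j=1}^nw_j\,p(\om f^{-k-j}),\qquad R(\om)=\sum_{j=1}^nw_j\,p(\om f^{k+j}).
\]
By \eqref{onJ},
\begin{equation}\label{LR}
L(\om g^i)=L(\om)\quad\text{and}\quad R(\om g^i)=R(\om f^i)\qquad\text{for }i\ge0.
\end{equation}

\smallskip\noindent\emph{The set $A$.}
Define
\begin{align*}
X&=\{\om:\|L(\om)-R(\om)\|\le\eta\},\\
Y&=\{\om:\|I(\om)-R(\om)\|\le\eta\},\\
E&=\{\om:\|R(\om f^i)-R(\om)\|\le2\eta\text{ for at least $\eps N$ integers }i\in[0,N)\},
\end{align*}
and let
\[
A=X\setminus(Y\cap E).
\]
Apply Lemma \ref{log} to $v_i=p(\om f^i)$ with $s=t=k$. By Chebyshev's inequality and \eqref{const}, every $f$-segment of length $N$ has at most $\eps N$ points outside $X$. If instead $v_i=p(\om g^if^k)$, then \eqref{onJ} and the definition of $h_j$ give
\[
R(\om g^i)=\sum_jw_jv_{i+j},\qquad I(\om g^i)=\sum_jw_jv_{i-k-j}.
\]
The lemma with $s=0$ and $t=k$ shows that every $g$-segment of length $N$ has at most $\eps N$ points outside $Y$.

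\smallskip\noindent\emph{The estimate along $g$.}
Suppose that a $g$-segment of length $N$ meets $X\setminus E$, and let $\om$ be its first point in that set. If $\om g^i\in X$ with $0\le i<N$, then \eqref{LR} gives $\|R(\om f^i)-R(\om)\|\le2\eta$. Since $\om\notin E$, this happens for fewer than $\eps N$ values of $i$. Now $A\subset(X\setminus E)\cup(G\setminus Y)$, so every $g$-segment of length $N$ has at most $2\eps N$ points in $A$.

\smallskip\noindent\emph{The estimate along $f$.}
Consider an $f$-segment of length $N$ which starts at $\om$ and is contained in $K$. Write $p_i$, $I_i$ and $R_i$ for the values of $p$, $I$ and $R$ at $\om f^i$, and let
\[
Z=\{i: 0\le i<N,\ \om f^i\in Y\cap E\}.
\]
It remains to prove that $|Z|\le40\eps N$. The point is that the colors $p_i$ with $i\in Z$ fall into few clusters, and yet each one is nearly orthogonal to the average of the colors that follow it.

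For $i\in Z$, the closed ball of radius $2\eta$ about $R_i$ contains at least $\eps N$ terms of the sequence $R_0,\dots,R_{2N-1}$. So a maximal subset of $Z$ whose vectors $R_i$ are pairwise more than $4\eta$ apart has at most $2/\eps$ elements. Using it, divide $Z$ into at most $2/\eps$ classes, in each of which the $R_i$ are within $8\eta$ of each other. Write $i\sim i'$ if $i$ and $i'$ are in $Z$ and in the same class. In that case $\|I_i-I_{i'}\|\le10\eta=\alpha^2/4$, and Lemma \ref{phi} gives
\[
\langle p_i,p_{i'}\rangle\ge\tfrac12 .
\]
On the other hand, for $i\in Z$,
\[
\sum_{j=1}^nw_j\langle p_i,p_{i+k+j}\rangle=\langle p_i,R_i\rangle\le\langle\Phi(I_i),I_i\rangle+\eta\le2\alpha.
\]
All the inner products are nonnegative. Summing over $i\in Z$, we obtain
\begin{equation}\label{upper}
S:=\sum_{i\in Z}\ \sum_{\substack{1\le j\le n\\ i\sim i+k+j}}w_j\le4\alpha|Z|.
\end{equation}

To bound $S$ from below, let $Q_m$ be the number of pairs $i\sim i'$ with $k<i'-i\le k+m$, for $1\le m\le n$. Cut $[0,N)$ into at most $2N/m$ intervals of at most $m$ integers each. Together with the classes, they divide $Z$ into at most $4N/(\eps m)$ cells. By the Cauchy--Schwarz inequality, at least $\eps m|Z|^2/(4N)$ ordered pairs lie in a common cell. At most $(2k+1)|Z|$ of these have $|i-i'|\le k$, and half of the others are counted by $Q_m$. Thus
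\[
Q_m\ge\frac{\eps m|Z|^2}{8N}-(k+1)|Z|.
\]
Put $w_{n+1}=0$. The numbers $w_m-w_{m+1}$ are positive, their sum is $1/H$, and $\sum_m m(w_m-w_{m+1})=1$. Hence
\[
S=\sum_{m=1}^n(w_m-w_{m+1})Q_m\ge\frac{\eps|Z|^2}{8N}-\frac{k+1}H|Z|.
\]
Comparing with \eqref{upper} and using \eqref{const}, we get $\eps|Z|^2/(8N)\le5\eps^2|Z|$. So $|Z|\le40\eps N$, and the segment has at most $41\eps N$ points outside $A$.
\end{proof}

The proposition applies to $f=x_0$ and $g=x_1$, with $(a,q,r,b)=(0,\frac12,\frac34,1)$ and $k=1$. So there is an absolute constant $C$ such that $x_0$ and $x_1$ have a $(C(\log N)^{-2/9},N)$-table in $F$ for every $N\ge2$.

\section{Pairs that play statistical ping-pong}

In general $f$ and $g$ may have many interlaced orbitals, and need not agree anywhere. We reduce to the previous case by showing that, if they do not play statistical ping-pong, then neither do $g$ and a suitable conjugate of $g$.

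\begin{theorem}\label{main}
Let $G$ be a subgroup of $\PL$ and let $f,g\in G$. Suppose that one of $f$ and $g$ approaches exactly one end of some orbital of $\langle f,g\rangle$. Then $f$ and $g$ play statistical ping-pong in $G$. Equivalently, every $f$-invariant mean on $G$ is singular to every $g$-invariant mean.
\end{theorem}

\begin{proof}
Let $(a,b)$ be the orbital. Exchanging $f$ and $g$ and reflecting $[0,1]$ if necessary, we may assume that $g$ approaches $b$ and is the identity on $[a,q]$ for some $q\in(a,b)$. In particular both elements are nontrivial, hence of infinite order. Since $g$ is linear just to the left of $b$, it has an orbital $(c,b)$ with $c\ge q$. Replacing $g$ by its inverse if necessary, we assume that $g(t)>t$ on $(c,b)$.

Suppose that an $f$-invariant mean $\mu$ and a $g$-invariant mean $\nu$ are not singular. Then there is a Borel set $B\subset\beta G$ on which they are nonzero and equivalent. Let $\nu_B$ be the restriction of $\nu$ to $B$. Call $w\in\langle f,g\rangle$ \emph{accessible} if $\nu_B$ and $\nu_Bw$ are not singular. The identity is accessible.

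We claim that if $w$ is accessible and $s\in\{f^{\pm1},g^{\pm1}\}$, then $ws^i$ is accessible for some $i\ge1$. Let $\rho$ be a nonzero measure which is absolutely continuous with respect to both $\nu_B$ and $\nu_Bw$. Let $\lambda=\mu$ if $s=f^{\pm1}$, and $\lambda=\nu$ otherwise. Then $\lambda$ is $s$-invariant, $\rho\ll\lambda$, and $\rho$ is carried by $B$. By Poincar\'e recurrence, $\lambda$-almost every point of $B$ returns to $B$ under a positive power of $s$. So for some $i\ge1$ the restriction of $\rho s^i$ to $B$ is nonzero. This restriction is absolutely continuous with respect to $\lambda$, and hence with respect to $\nu_B$. It is also absolutely continuous with respect to $\nu_Bws^i$, which proves the claim.

Let $t_0$ be the supremum of $w^{-1}(q)$ over the accessible elements $w$, and suppose that $t_0<b$. As $t_0$ is in the orbital, some $s\in\{f^{\pm1},g^{\pm1}\}$ satisfies $s^{-1}(t_0)>t_0$. Choose an accessible $w$ such that $t=w^{-1}(q)$ satisfies $s^{-1}(t)>t_0\ge t$. Then
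\[
(ws^i)^{-1}(q)=s^{-i}(t)\ge s^{-1}(t)>t_0\qquad\text{for all }i\ge1,
\]
which contradicts the claim. Hence $t_0=b$, and there is an accessible $w$ with $q'=w^{-1}(q)\in(c,b)$.

The conjugate $g'=w^{-1}gw$ is the identity on $[c,q']$. Both $w$ and $g$ fix $b$ and are linear just to its left, so $g'$ agrees with $g$ on $[r,b]$ for some $r\in(q',b)$. Proposition \ref{table}, applied to $g$ and $g'$ with the points $c<q'<r<b$, shows that they play statistical ping-pong. But $\nu$ is $g$-invariant and $\nu w$ is $g'$-invariant, and they are not singular because $w$ is accessible. This contradicts Lemma \ref{means}. So all pairs $\mu,\nu$ are singular, and the theorem follows from the same lemma.
\end{proof}

For elements with a single orbital, the theorem gives an alternative.

\begin{corollary}\label{alt}
Let $f,g\in\PL$ have one orbital each, and suppose that the two orbitals are different. Then exactly one of the following holds:
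\begin{enumerate}
\item for some $m\ge1$, the group $\langle f^m,g^m\rangle$ is isomorphic to $\ZZ^2$ or to $\ZZ\wr\ZZ$;
\item $f$ and $g$ play statistical ping-pong in $\langle f,g\rangle$.
\end{enumerate}
\end{corollary}

\begin{proof}
If the orbitals are disjoint, $f$ and $g$ generate $\ZZ^2$. If the closure of one orbital is contained in the other, a high power of the outer element moves the inner orbital off itself, and high powers generate $\ZZ\wr\ZZ$. In the remaining cases the orbitals cross, or are nested with one common end. Their union is then an orbital of $\langle f,g\rangle$ to which Theorem \ref{main} applies.

If $\langle f^m,g^m\rangle$ is amenable, it preserves a mean $\rho$ on $\langle f,g\rangle$. The means $\frac1m\sum_{i=0}^{m-1}\rho f^i$ and $\frac1m\sum_{i=0}^{m-1}\rho g^i$ are invariant under $f$ and $g$ respectively, and both dominate $\rho/m$. By Lemma \ref{means}, the two cases exclude each other.
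\end{proof}

The last argument also accounts for the group $\langle f,g\mid[f^2,g^2]\rangle$ mentioned in the introduction, which is nonamenable because it maps onto $\ZZ*(\ZZ/2)$.

From now on let $f$ and $g$ be as in Theorem \ref{main}, and let $G=\langle f,g\rangle$. By \cite{BrSq}, $G$ has no free subgroup of rank two. Ping-pong in the usual sense is nevertheless recovered if the exponents may depend on the point.

\begin{corollary}
For every $m\ge3$ there are permutations $\sigma(\om)=\om f^{i(\om)}$ and $\tau(\om)=\om g^{j(\om)}$ of $G$, with bounded exponents $i(\om)$ and $j(\om)$, which have order $m$ and generate the free product $(\ZZ/m)*(\ZZ/m)$.
\end{corollary}

\begin{proof}
Take a $(1/m,N)$-table $A$. Cut each coset $\om\langle f\rangle$ into segments of length $mN$. Each has at most $N$ points outside $A$, so it can be divided into $N$ sets of $m$ points, each having at most one point outside $A$. Let $\sigma$ permute every one of these sets cyclically. Then $\sigma^l(G\setminus A)\subset A$ for $0<l<m$. In the same way we obtain $\tau$ with $\tau^l(A)\subset G\setminus A$ for $0<l<m$. Both $A$ and its complement are nonempty, and Klein's ping-pong lemma applies.
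\end{proof}

Let $M_N(f)$ be the operator on $\ell^2(G)$ which averages over $f$-segments:
\[
(M_N(f)\xi)(\om)=\frac1N\sum_{i=0}^{N-1}\xi(\om f^i).
\]
It has norm $1$. Part (1) below says that almost invariant vectors of $f$ are almost orthogonal to those of $g$. Part (2) is the statement about finite sets announced in the introduction.

\begin{corollary}\label{finite}
There is a sequence $\eps_N\to0$ such that
\begin{enumerate}
\item $\|M_N(f)M_N(g)\|\le2\sqrt{\eps_N}$, and
\item for every finite set $U\subset G$,
\[
\sum_{\om\in U}\min\bigl\{M_N(f)1_U(\om),\ M_N(g)1_U(\om)\bigr\}\le2\eps_N|U|.
\]
\end{enumerate}
For $x_0$ and $x_1$ one can take $\eps_N=O((\log N)^{-2/9})$.
\end{corollary}

\begin{proof}
Choose $\eps_N\to0$ so that there is an $(\eps_N,N)$-table $A$ for each $N$. A given point of $G$ is of the form $\om g^i$, with $\om\in A$ and $0\le i<N$, in at most $\eps_NN$ ways. The same holds for $f$ and $G\setminus A$. So for every nonnegative summable function $u$,
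\[
\sum_{\om\in A}M_N(g)u(\om)\le\eps_N\|u\|_1,\qquad\sum_{\om\notin A}M_N(f^{\pm1})u(\om)\le\eps_N\|u\|_1.
\]
Taking $u=1_U$ gives (2). Taking $u=|\xi|^2$ and using convexity, we see that the operators $1_AM_N(g)$ and $1_{G\setminus A}M_N(f^{-1})$ have norm at most $\sqrt{\eps_N}$. The adjoint of the second is $M_N(f)1_{G\setminus A}$. Inserting $1_A+1_{G\setminus A}$ between $M_N(f)$ and $M_N(g)$ gives (1).
\end{proof}

Finally, the nonamenability produced by $f$ and $g$ cannot be destroyed by thinning out their orbits. Recall that a measured equivalence relation is \emph{hyperfinite} if, off a null set, it is an increasing union of Borel subrelations with finite classes.

\begin{corollary}
Let $G$ act freely on the right on a standard probability space, preserving the measure, and let $B$ be any set of positive measure. Then the equivalence relation on $B$ generated by the first return maps of $f$ and of $g$ is not hyperfinite.
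\end{corollary}

\begin{proof}
For $z\in B$, let $d_N(z)$ be the smaller of the proportions of $i\in[0,N)$ with $zf^i\in B$ and with $zg^i\in B$. By Birkhoff's theorem both proportions have positive limits almost everywhere on $B$. So $\int_Bd_N$ has a positive limit.

Suppose that the relation is an increasing union of subrelations $\mathcal R_l$ with finite classes. Define $d_{N,l}(z)$ like $d_N(z)$, but counting only the points in the $\mathcal R_l$-class of $z$. Since the action is free, each class can be identified with a finite subset of $G$. By Corollary \ref{finite}(2), the average of $d_{N,l}$ over each class is at most $2\eps_N$. As the measure is invariant, $\int_Bd_{N,l}\le2\eps_N$. Every point $zf^i$ or $zg^i$ lying in $B$ is equivalent to $z$, so $d_{N,l}$ increases to $d_N$ almost everywhere. Hence $\int_Bd_N\le2\eps_N\to0$, a contradiction.
\end{proof}

For $x_0$ and $x_1$ this holds in particular in the action of $F$ studied by Jiang and Wu \cite{JW}, whose orbit relation contains no free measure preserving action of the free group of rank two.

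\end{document}
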